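\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bsum}{\mathbin{\natural}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Inf}{Inf}

\begin{document}

\title[Stable cohomology of quantum representations]{Stable cohomology of quantum representations from a separable algebra}
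\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\C$ be an anomaly-free modular category over $\CC$, and let $V(S)$ be the Reshetikhin--Turaev representation of the mapping class group $\Gamma(S)$ of a labelled surface $S$. We show that $H^k(\Gamma(S);V(S))\cong H^k(\Gamma(S);\CC)\otimes V(S)^{\Gamma(S)}$ once the genus exceeds a linear function of $k$. This extends the theorems of Harer and Madsen--Weiss to quantum coefficients. The proof reduces all degrees and all surfaces to the separability of one commutative algebra in $\C$. As an application, the quantum representations of every modular category, unitary or not, are cohomologically rigid in large genus.
\end{abstract}

\maketitle

\section{Introduction}

Modular categories give rise to Topological Quantum Field Theories (TQFTs), and hence to the \emph{quantum representations} $V(S)$ of mapping class groups $\Gamma(S)$ \cite{Tur,BK}. With trivial coefficients, the cohomology of $\Gamma(S)$ is independent of $S$ in large genus \cite{Har85}, and over $\CC$ it is the polynomial ring on the classes $\kappa_i$ of degree $2i$ \cite{MW}. The stable cohomology with symplectic coefficients is also known \cite{Loo}. Our goal is to solve the corresponding problem for quantum coefficients. The general stability theorems for twisted coefficients \cite{Iva,RWW} do not apply here: they concern coefficient systems of finite degree, while $\dim V(S)$ grows exponentially with the genus. We prove the following.

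\begin{theorem}\label{thm:main}
Let $\C$ be an anomaly-free modular category over $\CC$, for instance the Drinfeld center of a spherical fusion category. There is a constant $c=c(\C)$ with the following property. If $S$ is a compact connected oriented surface of genus $g\geq c(k+2)$, with any number of labelled boundary circles, then the natural map
\[
H^k(\Gamma(S);\CC)\otimes V(S)^{\Gamma(S)}\longrightarrow H^k(\Gamma(S);V(S))
\]
is an isomorphism. Thus, in this range, $H^*(\Gamma(S);V(S))$ is the free $\CC[\kappa_1,\kappa_2,\dots]$-module on the invariant vectors.
\end{theorem}

Our use of separability has a parallel in the work of Yadav \cite{Yad}. For a suitable coHopf adjunction $U\dashv R$, he shows that separability of the Frobenius monoidal functor $R$, which is a condition at all pairs of objects, is decided by the single algebra $R(\unit)$. We assemble the coinvariants of the quantum representations into a commutative algebra $A$ in $\C$; it is $R(\unit)$ for the free $A$-module adjunction. We prove that $A$ is separable, and then use the resulting splitting $A\to A\otimes\cdots\otimes A$ to spread one copy of $A$ over many disjoint subsurfaces. The mapping class groups of these subsurfaces commute, and the K\"unneth formula kills the unwanted homology. We need only this splitting, and not the theorem of \cite{Yad} itself.

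A projective representation $V$ of a group $\Gamma$ is \emph{cohomologically rigid} if $H^1(\Gamma;\End V/\CC)=0$; it then has no nontrivial deformations. Since $\End V(S)$ is a quantum representation for the anomaly-free category $\C\boxtimes\C^{\mathrm{rev}}$, Theorem~\ref{thm:main} settles the rigidity problem in large genus for all modular categories.

\begin{theorem}\label{thm:app}
Let $\C$ be a modular category over $\CC$, and let $S$ be a labelled surface of genus $g$.
\begin{enumerate}
\item[\upshape(i)] Put $c'=c(\C\boxtimes\C^{\mathrm{rev}})$. If $g\geq c'(k+2)$, then
\[
H^k(\Gamma(S);\End V(S))\cong H^k(\Gamma(S);\CC)\otimes\End_{\Gamma(S)}V(S).
\]
In particular, $V(S)$ and all its direct summands are cohomologically rigid for $g\geq 3c'$.
\item[\upshape(ii)] Suppose that $\C$ is anomaly-free and $S$ is closed, and put $H=H^1(S;\CC)$. If $g\geq c(k+r+3)$, then
\[
H^k(\Gamma(S);V(S)\otimes H^{\otimes r})\cong H^k(\Gamma(S);H^{\otimes r})\otimes V(S)^{\Gamma(S)}.
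\]
\end{enumerate}
\end{theorem}

The earlier results in positive degree that we know concern special categories. Godfard proved rigidity for the $SU(2)$ and $SO(3)$ theories at prime level \cite{God}; his bound on the genus, unlike ours, does not depend on the level. For the double of a finite group $G$, the representation $V(S)$ is built from $G$-covers of $S$. In that setting the stable orbits were described by Dunfield and Thurston \cite{DT}, homological stability is due to Putman \cite{Put1}, and the stable homology is accessible through tangential structures \cite{GRW}; see also \cite{Put2} for level structures. These arguments work with a set of covers permuted by $\Gamma(S)$, which a general modular category does not provide.

\begin{remark}
Section~\ref{subsec:stability} adapts the method of Ellenberg, Venkatesh and Westerland for Hurwitz spaces \cite{EVW}. The stable homology of those spaces was computed by Landesman and Levy \cite{LL}, whose comparison with trivial coefficients is the model for Theorem~\ref{thm:main}. The cavities of Section~\ref{subsec:cavities} imitate topological boundary conditions in TQFT \cite{FSV}. We do not compute the space of invariant vectors (see \cite{DS} for its role in physics), and we do not estimate $c$.
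\end{remark}

Section~\ref{sec:background} collects background material. The algebra $A$ is constructed and shown to be separable in Section~\ref{sec:algebra}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:homology} and Theorem~\ref{thm:app} in Section~\ref{sec:app}.

\section{Background on modular categories and surfaces}\label{sec:background}

We work over $\CC$. Modular categories are recalled in Section~\ref{subsec:modular}, separable algebras in Section~\ref{subsec:sep}, mapping class groups in Section~\ref{subsec:mcg}, and quantum representations in Section~\ref{subsec:quantum}. General references are \cite{EGNO,FM,Tur}.

\subsection{Modular categories}\label{subsec:modular}
Let $\C$ be a (semisimple) modular category with twist $\theta$, trace $\tr$ and set of simple objects $\Irr(\C)$. We write $\dim X$ for the categorical dimension and $d(X)$ for the Frobenius--Perron dimension. The largest subobject of $X$ that is a sum of copies of $\unit$ is denoted by $X^{\mathrm{inv}}$. Put $K=\bigoplus_{X\in\Irr(\C)}X^*\otimes X$, and let $\eta:\unit\to K$ be the inclusion of the summand $X=\unit$.

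The category $\C$ is \emph{anomaly-free} if the Gauss sums $\sum_X\theta_X^{\pm1}(\dim X)^2$ are equal. Their common value $D$ is then a square root of the global dimension. For every modular category $\C$, the category $\C\boxtimes\C^{\mathrm{rev}}$ is anomaly-free, where $\C^{\mathrm{rev}}$ carries the reverse braiding.

\subsection{Separable algebras}\label{subsec:sep}
An algebra $(A,m)$ in $\C$ is \emph{separable} if there is a bimodule map $\Delta:A\to A\otimes A$ with $m\Delta=\id_A$. We allow $A=0$.

\begin{lemma}\label{lem:wedderburn}
Every algebra $A$ in $\C$ decomposes as $A_0\oplus J$, where $A_0$ is a separable subalgebra and $J$ is a nilpotent ideal.
\end{lemma}
\begin{proof}
Let $J$ be the largest nilpotent ideal. An algebra without nonzero nilpotent ideals in a finite tensor category is exact \cite{CST}. So the category of $A/J$-modules is semisimple, and $A/J$ is separable by \cite[Proposition~2.7]{DMNO}. Its Hochschild cohomology therefore vanishes in positive degrees. As in the classical Wedderburn theorem, $A/J$ lifts through each square-zero extension $A/J^{i+1}\to A/J^i$.
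\end{proof}

\subsection{Mapping class groups}\label{subsec:mcg}
Surfaces are compact, connected and oriented, and $\Gamma(S)$ is the group of isotopy classes of orientation-preserving diffeomorphisms fixing $\partial S$ pointwise. Let $T_n$ be the surface of genus $n$ with one boundary circle. If $\partial S\neq\emptyset$, we distinguish one boundary circle and use it to form the boundary connected sum $S\bsum T_n$. We use the following facts.

\begin{enumerate}
\item[(M1)] In genus at least $2k+2$, inclusions of surfaces induce isomorphisms on $H_k(\Gamma(-);\CC)$ \cite{Har85,Wah}. In genus at least $3$, the group $\Gamma(S)$ is perfect.

\item[(M2)] Let $S_0$ have genus $0$ and nonempty boundary, and put $S_g=S_0\bsum T_g$. There is a $\frac{g-3}{2}$-connected semi-simplicial $\Gamma(S_g)$-set whose set of $(p-1)$-simplices is $\Gamma(S_g)/\Gamma(S_{g-p})$. Its $i$-th face map is induced by the braid that moves the $i$-th of the last $p$ handles in front of the others \cite{HV}, \cite[Section~5.6]{RWW}.

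\item[(M3)] Let $S$ have positive genus, and let $I$ be an interval in the distinguished boundary circle. Consider isotopy classes of systems of disjoint, pairwise non-isotopic arcs with endpoints in $I$, none of them parallel to the distinguished circle. Such a system \emph{fills} if each complementary region is a disc, or an annulus around one of the other boundary circles. The space of filling systems with positive weights of fixed sum is contractible \cite[Section~1]{Har86}, \cite{Pen}. Moreover, $\Gamma(S)$ has a finite classifying space.

\item[(M4)] The complex of nonseparating multicurves on a surface of genus $g$ is $(g-2)$-connected \cite{Har85}.
\end{enumerate}

We also use a standard consequence of the Hochschild--Serre spectral sequence. Suppose that a central subgroup $\ZZ^p$ of a group $G$ acts trivially on a module. If the (co)homology of $G$ with these coefficients vanishes in degrees $\leq k$, then so does that of $G/\ZZ^p$. The same holds for the relative homology of a map of such extensions.

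\subsection{Quantum representations}\label{subsec:quantum}
Let $\C$ be anomaly-free. With the square root $D$ above, the Reshetikhin--Turaev construction is a TQFT without anomaly \cite[Chapters~IV, V]{Tur}, \cite{BK}. It assigns a vector $Z(M)\in V(\partial M)$ to each compact oriented $3$-manifold $M$ containing a $\C$-coloured ribbon graph. This assignment is compatible with diffeomorphisms, gluing, and the graphical calculus of $\C$. Further:

\begin{enumerate}
\item[(V1)] A graph in $S^3$ has value $D^{-1}$ times its evaluation. Surgery on a framed knot has the same effect as colouring the knot by $D^{-1}\sum_X(\dim X)X$.
\item[(V2)] The skein module of a handlebody $M$ maps isomorphically to $V(\partial M)$.
\item[(V3)] Cutting along a curve identifies the space of a surface with the direct sum, over $X\in\Irr(\C)$, of the spaces of the cut surface with new labels $X,X^*$. This is equivariant for the mapping class group of the cut surface.
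\end{enumerate}

Here, for a surface $S$ with labelled boundary, $V(S)$ is defined by capping each boundary circle with a disc containing a framed marked point. If we let the label $Y$ of the distinguished circle vary, then $V(S)=\Hom(Y,\sV(S))$ for an object $\sV(S)$ of $\C$ with a $\Gamma(S)$-action. By (V2),
\[
\sV_n:=\sV(T_n)=K^{\otimes n},\qquad \sV(S\bsum T_n)=\sV(S)\otimes \sV_n,
\]
and $\eta$ is the empty solid torus. The half twist exchanging $T_n$ and $T_{n'}$ acts by the braiding, and the boundary twist acts by $\theta$. The homology $H_q(\Gamma(S);\sV(S))$ is again an object of $\C$.

Suppose that an $X$-coloured line ends at $z\in\partial M$, and let $t:X\to\sV_n$. \emph{Inflation by $t$} means gluing a handlebody of genus $n$ to a disc around $z$ and continuing the line into the skein $t$. It induces a linear map $\Inf_t$ on TQFT spaces.

\section{A separable algebra from coinvariants}\label{sec:algebra}

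In this section we construct the algebra that controls the stable homology. It is defined in Section~\ref{subsec:prelim} and shown to have finite length in Section~\ref{subsec:finite}. We develop a graphical calculus for it in Section~\ref{subsec:cavities} and prove separability in Section~\ref{subsec:separable}.

\subsection{Preliminaries}\label{subsec:prelim}
The following is assumed in Sections~\ref{sec:algebra} and~\ref{sec:homology}.

\begin{condition}
$\C$ is an anomaly-free modular category over $\CC$.
\end{condition}

Let $B_n=H_0(\Gamma(T_n);\sV_n)$. Boundary connected sum makes $B=\bigoplus_nB_n$ a graded algebra, which is a quotient of the tensor algebra of $K$. Since braidings and twists are induced by mapping classes, $B$ is commutative and has trivial twist. Let $u:\unit\to B_1$ be the class of $\eta$, and put
\[
A=B/(u-1)=\operatorname{colim}\,(B_0\xrightarrow{u}B_1\xrightarrow{u}\cdots).
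\]
The canonical maps $\pi:\sV_n\to A$ are $\Gamma(T_n)$-invariant and multiplicative, and $\pi\eta$ is the unit of $A$.

\subsection{Finiteness}\label{subsec:finite}
A long sequence in a finite group has a consecutive block with product $1$. We need a version of this fact for fusion categories. For representations of a finite group, a statement of this kind is a theorem of Bergman and Isaacs \cite{BI}.

Let $M\in\C$, and let $Y$ be a family of subobjects $Y_X\subseteq X\otimes M$ indexed by $X\in\Irr(\C)$. For a quotient $Q$ of $M$, put
\[
\rho_Y(Q)=\sum_{X}d(X)\,d\bigl(\im(Y_X\to X\otimes Q)\bigr).
\]

\begin{lemma}\label{lem:slope}
Let $a\in\mathbb{R}$, and suppose that $\rho_Y(Q)\geq a\,d(Q)$ for all quotients $Q$ of $M$. Then $\rho_{Y\otimes W}(Q)\geq a\,d(Q)$ for all $W\in\C$ and all quotients $Q$ of $M\otimes W$.
\end{lemma}
\begin{proof}
Let $\varphi(W)$ be the minimum of $\rho_{Y\otimes W}(Q)-a\,d(Q)$ over the quotients $Q$ of $M\otimes W$. By assumption, $\varphi(\unit)=0$.

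The function $\varphi$ is additive. Indeed, taking direct sums of quotients gives $\varphi(W_1\oplus W_2)\leq\varphi(W_1)+\varphi(W_2)$. Conversely, given a quotient $Q$ of $M\otimes(W_1\oplus W_2)$, let $Q_1$ be the image of $M\otimes W_1$ and let $Q_2=Q/Q_1$. The image of $Y_X\otimes(W_1\oplus W_2)$ in $X\otimes Q$ maps onto the image of $Y_X\otimes W_2$ in $X\otimes Q_2$, and the kernel contains the image of $Y_X\otimes W_1$ in $X\otimes Q_1$. This gives the opposite inequality.

Tensoring a quotient with $W'$ shows that $\varphi(W\otimes W')\leq\varphi(W)d(W')$. The regular element $\omega=\sum_Xd(X)X$ of the real Grothendieck ring satisfies $W\omega=d(W)\omega$. Hence
\[
d(W)\varphi(\omega)\leq\varphi(W)d(\omega).
\]
If we multiply by $d(W)$ and sum over $W\in\Irr(\C)$, both sides become $d(\omega)\varphi(\omega)$. So each of these inequalities is an equality. Thus $\varphi$ is a multiple of $d$, and therefore $\varphi=0$.
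\end{proof}

\begin{lemma}\label{lem:pigeon}
Let $O\in\C$ and $n\geq\FPdim(\C)$. Then
\[
O^{\otimes n}=\sum_{0\leq i<j\leq n}O^{\otimes i}\otimes(O^{\otimes(j-i)})^{\mathrm{inv}}\otimes O^{\otimes(n-j)}.
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the quotient of the tensor algebra of $O$ by the ideal generated by the invariants of positive degree. Then $\Lambda_j^{\mathrm{inv}}=0$ for $j\geq1$, and we must show that $\Lambda_n=0$. Put
\[
Y^l_X=\sum_{i\leq l}(X\otimes\Lambda_i)^{\mathrm{inv}}\cdot\Lambda_{l-i}=Y_X^{l-1}\cdot\Lambda_1+(X\otimes\Lambda_l)^{\mathrm{inv}}\subseteq X\otimes\Lambda_l .
\]
We claim that $\rho_{Y^l}(Q)\geq(l+1)d(Q)$ for every quotient $Q$ of $\Lambda_l$.

The second summand maps onto $(X\otimes Q)^{\mathrm{inv}}$, so it contributes exactly $d(Q)$. This settles $l=0$. For $l>0$, the first summand contributes at least $l\,d(Q)$, by induction and Lemma~\ref{lem:slope}. It is a quotient of a sum of copies of the $\Lambda_j$ with $j\geq1$, so its image does not contain $\unit$. The two contributions therefore add, which proves the claim.

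On the other hand, $\rho_{Y^n}(\Lambda_n)\leq\FPdim(\C)\,d(\Lambda_n)$. Hence $\Lambda_n=0$.
\end{proof}

\begin{proposition}\label{prop:finite}
There is an integer $h\geq2$ such that $u:B_n\to B_{n+1}$ is an isomorphism for all $n\geq h$. In particular, $A\cong B_h$ is an object of $\C$.
\end{proposition}
\begin{proof}
Each $B_n$ has finite length, so it suffices to show that $u:B_{n-1}\to B_n$ is onto for $n\geq\FPdim(\C)$. Present a handlebody as a ball with $n$ handles, and arrange one foot of each handle in a row. Its skein module is spanned by graphs with one coupon in the ball and one strand of colour $O=\bigoplus_{X\in\Irr(\C)}X$ through each handle.

Apply Lemma~\ref{lem:pigeon} to the strands that enter the row of feet. We find that the skein module is spanned by graphs that miss a disc cutting off the feet $i+1,\dots,j$ from the ball, for some $i<j$. This disc is nonseparating, because the $j$-th handle joins its two sides. So the handlebody with its graph is diffeomorphic to the boundary connected sum of a handlebody of genus $n-1$ and an empty solid torus. Its class in $B_n$ is thus a multiple of $u$.
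\end{proof}

We fix $h$, and a morphism $s:A\to\sV_h$ with $\pi s=\id_A$.

\subsection{Cavities}\label{subsec:cavities}

\begin{definition}
A \emph{cavity} in a $3$-manifold is a boundary component $\Xi$, say of genus $n$, from which one $A$-coloured line emanates. This line is the \emph{output} of the cavity. We evaluate a manifold with cavities by applying, at each cavity, the functional
\[
V(\Xi)\cong\Hom(A,\sV_n)\to\CC,\qquad f\mapsto D^{-1}\tr(\pi f).
\]
\end{definition}

The functional does not depend on the parametrization of $\Xi$, because $\pi$ is invariant. So the value depends only on the diffeomorphism type of the manifold relative to its other boundary components. Framings of $A$-lines do not matter, as $\theta_A=\id$. We also allow an $A$-line to \emph{end} at any other point of a cavity; this means that we first inflate by $s$ at that point.

\begin{lemma}\label{lem:rules}
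The following rules hold.
\begin{enumerate}
\item[\upshape(a)] A spherical cavity is the unit of $A$. An unknotted ring-shaped cavity around a cap $X^*\otimes X\to\unit$ is the component $X^*\otimes X\to A$ of $\pi$.
\item[\upshape(b)] Suppose that a properly embedded disc misses the graph and that its boundary is a nonseparating curve on a cavity. Then cutting along the disc does not change the value.
\item[\upshape(c)] An $A$-line that ends on a cavity next to the output may instead be multiplied into the output.
\item[\upshape(d)] If the output of one cavity ends on another cavity, it may be replaced by a tunnel joining the two.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), close up the picture in $S^3$ with an arbitrary morphism, and use (V1) and the nondegeneracy of the trace pairing. In (b), the manifold is the boundary connected sum of the cut manifold with an empty solid torus, and $\pi\eta$ is the unit.

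For (c), let more generally an $X$-line end next to the output, and inflate by $t:X\to\sV_{n'}$. On $f\in\Hom(A,\sV_n\otimes X)$, the resulting functional is
\begin{equation}\label{eq:absorb}
D^{-1}\tr\bigl(\pi(\id\otimes t)f\bigr)=D^{-1}\tr\bigl(m(\pi\otimes\pi t)f\bigr).
\end{equation}
Taking $t=s$ gives (c).

For (d), we first record a general formula. Let $\ell$ be a framed arc in $M$ from an unmarked boundary component $\Xi$ of genus $n$ to a different boundary component. Let $M_\ell$ be $M$ with $\ell$ drilled out, and let $(M,\ell)$ be $M$ with $\ell$ coloured by $\sV_n$. Then
\begin{equation}\label{eq:tunnel}
Z(M_\ell)=\Inf_{\id}\,(D^{-1}\tr\otimes\id)\,Z(M,\ell),
\end{equation}
where $\tr$ is applied to the factor $V(\Xi)=\End(\sV_n)$. Indeed, $M_\ell$ is obtained by attaching a $1$-handle at the ends of $\ell$ and doing surgery on the union of $\ell$ and the core of the handle. Apply (V1) to this surgery. Decomposing $\sV_n$ into simple objects on the right side of \eqref{eq:tunnel} gives the same sum, with the trace supplying the weights $\dim X$.

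In (d), the output is a $\sV_n$-line followed by $\pi$, and so it is inflated by $s\pi$. By \eqref{eq:absorb}, we may inflate by $\id_{\sV_n}$ instead. Now apply \eqref{eq:tunnel}.
\end{proof}

\subsection{Separability}\label{subsec:separable}

\begin{theorem}\label{thm:separable}
The commutative algebra $A$ is separable.
\end{theorem}
\begin{proof}
For $X\in\C$, let $\hat e_X:X\to X\otimes A$ be given by a ring-shaped cavity around the strand $X$. Let $e_X$ be the corresponding endomorphism of the free right module $X\otimes A$.

By Lemma~\ref{lem:rules}(c,d), $e_X^2$ consists of two parallel rings joined by a tunnel. The tunnel cuts the annulus between the rings into a disc, and cutting along this disc leaves one ring. So $e_X^2=e_X$ by Lemma~\ref{lem:rules}(b).

Next, let $\tilde f:X\otimes A\to X'\otimes A$ be the module map induced by some $f:X\to X'\otimes A$. In $\tilde fe_X$, slide the coupon $f$ through the ring. The ring now encircles $X'$ and an $A$-line, and this $A$-line is afterwards multiplied into the output. By Lemma~\ref{lem:rules}(c), we may let it end on the ring instead. We then move its endpoint along the ring until the line no longer passes through the hole. The result is $e_{X'}\tilde f$.

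Thus $e$ is an idempotent natural endomorphism of the identity functor on free $A$-modules. It preserves every direct summand of a free module, and it acts as $0$ or $1$ on each indecomposable summand.

Write $A=A_0\oplus J$ as in Lemma~\ref{lem:wedderburn}, and decompose $X\otimes A_0=\bigoplus_iP_i$ into simple $A_0$-modules. Then $X\otimes A=\bigoplus_iP_i\otimes_{A_0}A$. Each summand is indecomposable, since its endomorphism ring is $\CC$ modulo a nilpotent ideal. Hence $e_X$ is induced from an endomorphism of $X\otimes A_0$, and $\hat e_X$ factors through $X\otimes A_0$. By Lemma~\ref{lem:rules}(a), this says that $\pi(K)\subseteq A_0$. Since $\pi(K)$ generates $A$, we get $A=A_0$.
\end{proof}

We fix a bimodule map $\Delta:A\to A\otimes A$ with $m\Delta=\id_A$.

\section{Stable homology from separability}\label{sec:homology}

We prove the homological form of Theorem~\ref{thm:main}. Stability is established in Section~\ref{subsec:stability}. In Section~\ref{subsec:operators} we use $\Delta$ to attach operators to subsurfaces, and in Section~\ref{subsec:vanishing} we deduce a vanishing result. These are combined in Section~\ref{subsec:proof}.

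\subsection{Stability}\label{subsec:stability}
Let $M=\bigoplus_{g\geq0}M_g$ be a graded right $B$-module. For each $g$, define a complex $\cK(M)_g$ whose $p$-th term is $M_{g-p}\otimes K^{\otimes p}$. Its differential is $\sum_{i=1}^p(-1)^{i-1}\partial_i$, where $\partial_i$ braids the $i$-th factor $K$ to the front, as in (M2), and lets it act on $M$. We say that $M$ is \emph{stable from $a$} if $u:M_g\to M_{g+1}$ is an isomorphism for all $g\geq a$.

\begin{lemma}\label{lem:koszul}
Let $a,b\geq0$.
\begin{enumerate}
\item[\upshape(a)] If $M$ is stable from $a$, then $H_p(\cK(M)_g)=0$ for $g\geq a+p+1$.
\item[\upshape(b)] If $H_0(\cK(M)_g)=H_1(\cK(M)_g)=0$ for all $g>b$, then $M$ is stable from $b+h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The maps $x\mapsto(-1)^px\otimes\eta$ form a null-homotopy of $u:\cK(M)_g\to\cK(M)_{g+1}$. If $g\geq a+p+1$, then $u$ is an isomorphism on the terms of index at most $p+1$, and hence on $H_p$.

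(b) Let $F_0=\bigoplus_{n\leq b}M_n\otimes B$, let $L=\ker(F_0\to M)$, and let $F_1=\bigoplus_{n\leq b}L_n\otimes B$. Put $M'=\operatorname{coker}(F_1\to F_0)$. The map $M'\to M$ is an isomorphism in degrees $\leq b$. For $g>b$, the object $M_g$ is the cokernel of $M_{g-2}\otimes K^{\otimes2}\to M_{g-1}\otimes K$, and $M'_g$ is a quotient of the corresponding cokernel for $M'$. By induction, $M'\cong M$. Both $F_0$ and $F_1$ are stable from $b+h$, and so is their cokernel.
\end{proof}

\begin{proposition}\label{prop:stability}
Let $S$ be a labelled surface with nonempty boundary and genus $g\geq(h+3)(q+1)-1$. Then
\[
u:H_q(\Gamma(S);\sV(S))\to H_q(\Gamma(S\bsum T_1);\sV(S\bsum T_1))
\]
is an isomorphism.
\end{proposition}
\begin{proof}
In the notation of (M2), the objects $M^q_g=H_q(\Gamma(S_g);\sV(S_g))$ form a graded $B$-module $M^q$. By Shapiro's lemma, the augmented semi-simplicial set in (M2) gives a spectral sequence with
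\[
E^1_{p,q}=H_q(\Gamma(S_{g-p});\sV(S_g))=M^q_{g-p}\otimes K^{\otimes p},\qquad E^2_{p,q}=H_p(\cK(M^q)_g).
\]
It converges to zero for $p+q\leq(g-1)/2$.

Assume the claim for all smaller $q$, and let $g\geq(h+3)q+3$ and $p\in\{0,1\}$. No differential $d^r$ with $r\geq2$ leaves position $(p,q)$. The incoming ones start at $(p+r,q-r+1)$, where $E^2$ vanishes by Lemma~\ref{lem:koszul}(a). Since $g\geq2q+3$, we get $E^2_{p,q}=E^\infty_{p,q}=0$. By Lemma~\ref{lem:koszul}(b), $M^q$ is stable from $(h+3)q+2+h$.
\end{proof}

\subsection{Operators from subsurfaces}\label{subsec:operators}
Let $\Sigma$ be a labelled surface with nonempty boundary. Fix a disc $P_0$ in its interior, points $z_1,\dots,z_l\in\partial P_0$ with $l\geq1$, and a rooted binary tree $\mathfrak t\subset P_0$ with leaves $z_j$. Let $\Sigma^+$ be obtained by replacing a small disc around each $z_j$ by a copy of $T_{h+1}$.

\begin{definition}
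Let $P\subset\Sigma$ be obtained from $P_0$ by attaching bands away from the $z_j$. Define $\Theta_P:V(\Sigma)\to V(\Sigma^+)$ as follows. In the cylinder over the capped surface, make $P\times[\frac12,\frac34]$ into a cavity. Lead its output from the underside down to the root of $\mathfrak t\times\{\frac14\}$. Colour this tree by $A$, with $\Delta$ at each vertex. From each leaf, let the line rise beside the cavity to $(z_j,1)$, and inflate there by $s\otimes\eta$.
\end{definition}

For a subsurface $W\subset\Sigma^+$, let $N_W$ be the kernel of the projection from $V(\Sigma^+)$ to its $\Gamma(W)$-coinvariants.

\begin{lemma}\label{lem:theta}
The operators $\Theta_P$ have the following properties.
\begin{enumerate}
\item[\upshape(a)] Let $P'$ be $P$ with one more band. Let $\gamma\subset P'$ be a simple closed curve that runs once over this band, and passes through $z_j$ but through no other $z_i$. Let $W\subset\Sigma^+$ be an annular neighbourhood of $\gamma$, including the copy of $T_{h+1}$ at $z_j$. Then $\Theta_{P'}-\Theta_P$ takes values in $N_W$.
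\item[\upshape(b)] If $\Sigma=T_n$, then $\pi\,\Theta_P(x)=\pi x$ for all $x\in V(\Sigma)$.
\item[\upshape(c)] Let $S'\subset\Sigma$ be a subsurface disjoint from $\mathfrak t$. Suppose that $S'$ lies in the union of $P$ and some discs in $\Sigma$ that are components of the complement of $P$ and do not meet the $z_j$. Then $\Theta_P\,\phi=\Theta_P=\phi\,\Theta_P$ for all $\phi\in\Gamma(S')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Define $\Theta'$ by adding to the picture for $\Theta_P$ a ring-shaped cavity parallel to $\gamma$, just below the top surface, whose output is multiplied into the line ending at $z_j$. We compare $\Theta'$ with both operators.

\emph{First, $\Theta'=\Theta_{P'}$.} Since $A$ is commutative and $\Delta$ is a bimodule map, the new multiplication vertex can be moved down the $j$-th line and along the upper side of the tree to the root. The output of the ring now runs between the tree and the cavity over $P$. By Lemma~\ref{lem:rules}(c), we may let it end on this cavity. Slide the endpoint back along the underside of the cavity and up its side at $z_j$. By Lemma~\ref{lem:rules}(d), the resulting short line can be replaced by a tunnel. The ring has become a handle of the cavity with both feet near $z_j$. Slide these feet along the top of the cavity, following $\gamma$ in its two directions until it leaves $P$. This gives the cavity over $P'$.

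\emph{Second, $\Theta'\equiv\Theta_P$ modulo $N_W$.} Regard the output of the ring as a $K$-line followed by $\pi$. Then at $z_j$ we inflate by
\[
(s\otimes\eta)\,m\,(\id_A\otimes\pi):A\otimes K\to\sV_{h+1}.
\]
This morphism and $s\otimes\id_K$ have the same image in $B_{h+1}\cong A$. As $T_{h+1}\subset W$, we may inflate by $s\otimes\id_K$ instead, modulo $N_W$. By \eqref{eq:tunnel}, this amounts to inflating by $s$ and drilling out both the ring and a short tunnel from the ring to the top surface. We have then drilled out an arc that is parallel to the boundary along $\gamma$. Slide one of its ends back along $\gamma$. This diffeomorphism is supported over $W$, and it turns the manifold into the one obtained by inflating by $s\otimes\eta$. So the two vectors differ by the action of an element of $\Gamma(W)$.

(b) Each band of $P$ lies on a simple closed curve through $z_1$ as in (a), and $\pi$ kills every $N_W$. So we may assume that $P=P_0$. The cavity is then the unit of $A$. Move the points $z_j$ along $\mathfrak t$ to the root. Up to a mapping class, $\Theta_P(x)$ becomes the tensor product of $x$ with $(s\otimes\eta)^{\otimes l}\Delta^{(l)}(1)$, where $\Delta^{(l)}:A\to A^{\otimes l}$ is the iterate of $\Delta$ given by $\mathfrak t$. Now use that $\pi$ is multiplicative and $m\Delta=\id_A$.

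(c) By Lemma~\ref{lem:rules}(b), adding the discs to $P$ does not change $\Theta_P$. So assume that $S'\subset P$. The diffeomorphism $\phi\times\id$ of $S'\times[0,\frac12]$ extends by the identity to the whole manifold. It acts as $\phi$ on the bottom surface, trivially on the top surface, and by some diffeomorphism on the cavity. Hence $\Theta_P\phi=\Theta_P$. The other equality follows in the same way from $S'\times[\frac34,1]$.
\end{proof}

\subsection{Vanishing}\label{subsec:vanishing}
For a labelled surface $S$, let $N(S)$ be the kernel of $V(S)\to V(S)_{\Gamma(S)}$. We start with the K\"unneth argument.

\begin{lemma}\label{lem:kunneth}
Let $W_i$, $i\in\mathcal A$, be finitely many disjoint subsurfaces of $\Sigma^+$ of genus at least $3$, whose boundary curves are essential and pairwise non-isotopic. Put
\[
G_{\mathcal A}=\prod_{i\in\mathcal A}\Gamma(W_i)\subseteq\Gamma(\Sigma^+),\qquad
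F_{\mathcal A}=\sum_{\mathcal B\subseteq\mathcal A,\ |\mathcal B|=k+1}\ \bigcap_{i\in\mathcal B}N_{W_i}.
\]
Then $H_q(G_{\mathcal A};F_{\mathcal A})=0$ for $q\leq k$.
\end{lemma}
\begin{proof}
The assumption on the curves ensures that the product embeds; see \cite[Section~3.6]{FM}. By (V3), $V(\Sigma^+)$ is a direct sum of external tensor products $\bigotimes_iV(W_i)$, with various labels. Filter each factor by $N(W_i)\subseteq V(W_i)$. Then $F_{\mathcal A}$ is a step of the product filtration. Its graded pieces are external tensor products in which at least $k+1$ factors have the form $N(W_i)$.

Since $H_1(\Gamma(W_i);\CC)=0$, the long exact sequence in homology gives $H_0(\Gamma(W_i);N(W_i))=0$. The claim now follows from the K\"unneth formula.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $S$ be a labelled surface with positive genus and nonempty boundary, and let $k\geq0$. There are $n\geq h$ and $r:\unit\to\sV_n$, with $\pi r$ the unit of $A$, such that $v\mapsto v\otimes r$ induces the zero map
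\[
H_k(\Gamma(S);N(S))\longrightarrow H_k(\Gamma(S\bsum T_n);V(S\bsum T_n)).
\]
\end{proposition}
\begin{proof}
Put $\Gamma=\Gamma(S)$ and $N=N(S)$.

\smallskip
\emph{Step 1: weighted arc systems.} Identify the interval $I$ of (M3) with $[0,1]$. To every weighted filling system, add the arc parallel to the rest of the distinguished circle, with a fixed positive weight, and normalize the total weight to $\frac12$. Let $\mathcal X$ be the resulting contractible $\Gamma$-space. From now on, filling systems are required to contain this extra arc.

For $w\in\mathcal X$, thicken each arc $\alpha$ to a band of width $w_\alpha$, so that the feet of the bands tile $I$. The band of $\alpha$ has feet $I_\alpha^-$ and $I_\alpha^+$, in this order. Its leaves join $x\in I^-_\alpha$ to $\mu_\alpha-x\in I^+_\alpha$, for some number $\mu_\alpha$. These data are $\Gamma$-equivariant, and they depend continuously on $w$ as long as $w_\alpha>0$.

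Choose a contractible simplicial complex $E$ with a free cocompact $\Gamma$-action, and an equivariant map $E\to\mathcal X$. By compactness, there is $\varepsilon>0$ such that, at every point of $E$, the arcs of weight at least $\varepsilon$ already fill.

\smallskip
\emph{Step 2: a fixed set of chords.} Choose $0<\delta<\lambda\leq\varepsilon/(k+4)$ with $\delta/\lambda$ irrational. Let $(x_j,y_j)$, $1\leq j\leq l$, be all the pairs with $0<x<y<1$ such that
\[
x+y=i\delta\quad\text{and}\quad y-x\in(i+2\ZZ)\lambda\qquad\text{for some }i\in\ZZ .
\]
The $2l$ numbers $x_j,y_j$ are distinct. Call $(\alpha,j)$ \emph{active} at $w$ if $w_\alpha>0$, the points $x_j$ and $y_j$ are interior to $I_\alpha^-$ and $I^+_\alpha$ respectively, and $|x_j+y_j-\mu_\alpha|<\delta$. This is an open condition on $w$.

An arc of weight at least $\varepsilon$ belongs to at least $(\varepsilon-2\delta)/\lambda-1\geq k+1$ active pairs. If $(\alpha,j)$ and $(\alpha,j')$ are distinct active pairs, their integers $i$ differ by at most $1$. So their sums $x+y$ differ by at most $\delta$, while their differences $y-x$ differ by at least $\lambda$. Hence the two chords are nested. It follows that the pairs active at $w$ are realized by \emph{disjoint} arcs $\alpha_j$, where $\alpha_j$ runs from $x_j$ to $y_j$ inside the band of $\alpha$.

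Call a set of pairs \emph{good} if there is a filling system each of whose arcs occurs in at least $k+1$ of the pairs. Every point of $E$ has a neighbourhood on which some good set is active. For a vertex $e$ of $E$, let $\mathcal A(e)$ be the set of pairs that are active on the whole closed star of $e$. After sufficiently many barycentric subdivisions, every $\mathcal A(e)$ is good. For a simplex $t$, put $\mathcal A(t)=\bigcup_{e\in t}\mathcal A(e)$. These sets are equivariant and increase with $t$, and all pairs in $\mathcal A(t)$ are active on $t$.

\smallskip
\emph{Step 3: the vector $r$.} Take a disc with $I$ in its boundary. Attach one band for each $j$, in the pattern of the chords, so as to get disjoint arcs $\beta_j$ from $x_j$ to $y_j$ that run over distinct bands. Attach further bands to make the boundary connected, and call the result $F$. Glue $S$ to $F$ along an interval slightly larger than $I$, and put $\Sigma=S\bsum F$.

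Let $P\subset F$ be a regular neighbourhood of $I\cup\bigcup_j\beta_j$, and choose $z_j\in\partial P$ beside $\beta_j$. Choose $P_0\subset P$ and $\mathfrak t$ as in Section~\ref{subsec:operators}, with $\mathfrak t$ disjoint from $S$. Then $\Sigma^+=S\bsum T_n$ for some $n>h$. For a system $\sigma$ of arcs in $S$, let $P_\sigma$ be $P$ with bands along $\sigma$, and put
\[
\Phi_\sigma(v)=\Theta_{P_\sigma}(v\otimes\eta\otimes\cdots\otimes\eta)\qquad(v\in V(S)),
\]
with one factor $\eta$ for each handle of $F$. Since $P\subset F$, we have $\Phi_\emptyset(v)=v\otimes r$ for some $r:\unit\to\sV_n$. By Lemma~\ref{lem:theta}(b), $\pi r$ is the unit.

For a pair $(\alpha,j)$, push the closed curve $\alpha_j\cup\beta_j$ slightly so that it passes through $z_j$. Let $W_{\alpha,j}\subset\Sigma^+$ be the corresponding subsurface of genus $h+1$, as in Lemma~\ref{lem:theta}(a). Its isotopy class depends only on $(\alpha,j)$, and $\phi W_{\alpha,j}=W_{\phi\alpha,j}$ for $\phi\in\Gamma$. For simultaneously active pairs, the curves $\alpha_j\cup\beta_j$ are disjoint and homologically independent. So Lemma~\ref{lem:kunneth} applies to each $\mathcal A(t)$. We write $G_t$ and $F_t$ for the resulting group and module. Both increase with $t$.

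We claim that
\begin{equation}\label{eq:contained}
N\otimes r\subseteq F_e\qquad\text{for every vertex }e\text{ of }E.
\end{equation}
Let $\sigma$ be a filling system showing that $\mathcal A(e)$ is good. For $\tau\subseteq\sigma$, put
\[
\Psi_\tau=\sum_{\nu\subseteq\tau}(-1)^{|\nu|}\,\Phi_{(\sigma\setminus\tau)\cup\nu},\qquad\text{so that}\qquad \Phi_\emptyset=\sum_{\tau\subseteq\sigma}\Psi_\tau .
\]
As $\sigma$ fills, $P_\sigma$ and its complementary discs in $S$ cover all of $S$ except a collar of the boundary. By Lemma~\ref{lem:theta}(c), $\Psi_\emptyset=\Phi_\sigma$ vanishes on $N$. If $\tau\neq\emptyset$, pick $\alpha\in\tau$. Then $\Psi_\tau$ is a signed sum of differences $\Phi_{\sigma'\cup\{\alpha\}}-\Phi_{\sigma'}$ with $\sigma'\subseteq\sigma\setminus\{\alpha\}$. By Lemma~\ref{lem:theta}(a), it takes values in $N_{W_{\alpha,j}}$ for \emph{every} $j$ with $(\alpha,j)\in\mathcal A(e)$. There are at least $k+1$ such $j$. This proves \eqref{eq:contained}.

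\smallskip
\emph{Step 4: a null-homotopy.} Put $G=\Gamma(\Sigma^+)$, and let $C_*=C_*(G;V(\Sigma^+))$ be the bar complex. The subgroup $\Gamma$ acts on $C_*$ by conjugation, and the hyperhomology of $\Gamma$ with coefficients in $C_*$ is $H_*(G\rtimes\Gamma;V(\Sigma^+))$. The inclusion $\Gamma\to G$ factors through the multiplication map $G\rtimes\Gamma\to G$. It therefore suffices to show that the equivariant chain map
\[
\chi:C_*(E)\otimes N\longrightarrow N\xrightarrow{\ -\otimes r\ }C_0\subseteq C_*
\]
is equivariantly null-homotopic through degree $k$.

We construct a homotopy $\mathcal H$ with $\mathcal H(t\otimes N)\subseteq C_{\dim t+1}(G_t;F_t)$, by induction on $\dim t\leq k$. For $v\in N$, the chain $\chi(t\otimes v)-\mathcal H(\partial t\otimes v)$ is a cycle. It lies in $C_{\dim t}(G_t;F_t)$: for a vertex this is \eqref{eq:contained}, and otherwise it holds because $G_t$ and $F_t$ increase with $t$. By Lemma~\ref{lem:kunneth}, it is a boundary in that complex. Choose $\mathcal H(t\otimes v)$ to bound it, linearly in $v$, for one simplex $t$ in each orbit. Since the action on $E$ is free, $\mathcal H$ extends equivariantly.
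\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proof}
We take $c=h+4$. The dual of $V(S)$ is the quantum representation of the oppositely oriented surface. So it suffices to show that the comparison map
\[
\psi_S:H_k(\Gamma(S);V(S))\longrightarrow H_k(\Gamma(S);\CC)\otimes V(S)_{\Gamma(S)}
\]
is an isomorphism.

\smallskip
\emph{Surfaces with boundary.} Here we only assume $g\geq(h+3)(k+1)$. By Proposition~\ref{prop:stability} and (M1), multiplication by $u^n$ identifies $\psi_S$ with $\psi_{S\bsum T_n}$ for all $n$.

Let $r$ be as in Proposition~\ref{prop:vanishing}. Its class in $B_n\cong A$ is $u^n$, so multiplication by $r$ is injective on $H_k(\Gamma(S);V(S))$. It also kills the image of $H_k(\Gamma(S);N(S))$, which is $\ker\psi_S$. Hence $\psi_S$ is injective.

For surjectivity, take $n\geq2k+2$ and $\Sigma=T_n$. Let $P$ be $\Sigma$ minus a collar, with a single point $z_1$ and a short tree near $\partial P$. Put $w=\Theta_P(\eta^{\otimes n})$. By Lemma~\ref{lem:theta}(b,c), $\pi w$ is the unit, and $w$ is fixed by $\Gamma(S')$ for a subsurface $S'\cong T_n$ of $\Sigma^+$. Put $S^+=S\bsum\Sigma^+$. For $v\in V(S)$, the $\Gamma(S')$-invariant vector $v\otimes w$ defines a map
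\[
H_k(\Gamma(S');\CC)\longrightarrow H_k(\Gamma(S^+);V(S^+)).
\]
Its composite with $\psi_{S^+}$ is $x\mapsto x\otimes[v]u^{n+h+1}$. By (M1) and Proposition~\ref{prop:stability}, such elements span the target of $\psi_{S^+}$. So $\psi_{S^+}$ is onto, and hence so is $\psi_S$.

\smallskip
\emph{Closed surfaces.} We follow the usual argument for closing the last boundary circle \cite{Wah}. Let $S^\circ$ be $S$ minus a disc, with label $\unit$, so that $V(S^\circ)=V(S)$. The map $\Gamma(S^\circ)\to\Gamma(S)$ is onto, so the coinvariants agree. By (M1) and the previous case, it suffices to show that the relative homology of this map with coefficients in $V(S)$ vanishes in degrees $\leq k+1$.

Compare the actions of the two groups on the complexes of (M4). Each has one orbit of $p$-simplices. Thus it suffices to prove the same vanishing for the map between the stabilizers of a $p$-simplex, for $p\leq k+1$, with coefficients twisted by the orientation character. Each stabilizer is an extension of the group of signed permutations of the curves by the quotient of the mapping class group of the cut surface by a central $\ZZ^{p+1}$. By Hochschild--Serre, we are reduced to the two cut surfaces.

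These have nonempty boundary and genus $g-p-1\geq(h+3)(k+2)$. By (V3), $V(S)$ is a sum of quantum representations for each of them, and the coinvariants agree. By the previous case and (M1), the map between their homology groups is an isomorphism in degrees $\leq k+1$. \qed

\section{Application to rigidity and symplectic coefficients}\label{sec:app}

We now deduce the two parts of Theorem~\ref{thm:app}.

\subsection{Proof of Theorem~\ref{thm:app}(i)}
For an arbitrary modular category $\C$, the representation $V(S)$ is projective and $\End V(S)$ is linear. The quantum representation of $\C^{\mathrm{rev}}$ with dual labels is $V(S)^*$. So $\End V(S)$ agrees projectively with a quantum representation of $\C\boxtimes\C^{\mathrm{rev}}$. Since $\Gamma(S)$ is perfect, the two linear representations agree. The displayed isomorphism now follows from Theorem~\ref{thm:main}.

For $k=1$ its right side is zero. If $V'$ is a nonzero direct summand of $V(S)$, then $\End V'/\CC$ is a direct summand of $\End V(S)$. Hence $V'$ is cohomologically rigid. \qed

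\subsection{Proof of Theorem~\ref{thm:app}(ii)}
We use the fibre powers of the universal curve, as in \cite{Loo}. Let $Q=V(S)/V(S)^{\Gamma(S)}$. Apply Theorem~\ref{thm:main} to $S$ with $n\geq0$ discs removed and all labels equal to $\unit$. It shows that the mapping class group of this surface has no cohomology with coefficients in $Q$ in degrees $\leq k+r$. Dividing by the boundary twists, we get the same vanishing on the moduli stack $\mathcal M_{g,n}$.

Let $\mathcal Y\to\mathcal M_g$ be the $r$-th fibre power of the universal curve. It is stratified by copies of the $\mathcal M_{g,n}$ with $n\leq r$. The Gysin sequences of this stratification give $H^q(\mathcal Y;Q)=0$ for $q\leq k+r$. The derived pushforward of the constant sheaf to $\mathcal M_g$ splits into its cohomology sheaves \cite{Del}, and $H^{\otimes r}$ is a direct summand of the $r$-th one. Hence $H^q(\Gamma(S);Q\otimes H^{\otimes r})=0$ for $q\leq k$. The long exact sequence in cohomology gives the result. \qed

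\end{document}
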